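\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=3.3cm,vmargin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\MM}{\overline{\mathcal{M}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ud}{\mathrm{d}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}

\title[Independence of kappa classes]{Independence of kappa classes beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

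\begin{document}

\begin{abstract}
We prove that any fixed finite set of kappa classes on $\M_g$ satisfies no relation below degree $g-o(g)$, and that the Chern characters $\ch_5,\ch_7,\ldots$ of the Hodge bundle satisfy no relation up to degree $(2g-3)/3$. The stable range ends in degree $g/3$.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

The tautological ring $R^\bullet(\M_g)$ of Mumford \cite{mumford} is generated by the classes $\kappa_1,\kappa_2,\ldots$, and the basic problem is to find all relations among them. For stable pointed curves of genus one the corresponding problem was solved by Petersen \cite{petersen}, who proved that the relations proposed by Getzler are the only ones.

On $\M_g$ there are no relations in the stable range, i.e.\ in degrees at most $g/3$ \cite{boldsen}, and the ring vanishes above degree $g-2$ \cite{looijenga}. Two descriptions have been proposed for the degrees in between. Faber \cite{faber} conjectured that the ring is Gorenstein. Pandharipande and Pixton \cite{pp} proved the Faber--Zagier relations, which begin just above degree $g/3$, and conjectured that there are no others. Both conjectures hold for $g\leq 23$. Pixton \cite{pixton} has recently shown that for $g=25$ the first is false and the second is true. The second is open in general. Its extension to stable pointed curves fails in cohomology already on $\MM_{2,14}$ \cite{ckppps}.

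To prove a list of relations complete one has to show that classes are independent. In this paper we do so for several large families of monomials, far outside the stable range. A \emph{relation} will mean a nonzero homogeneous element of $\Q[\kappa_1,\kappa_2,\ldots]$, with $\deg\kappa_a=a$, which vanishes in $H^\bullet(\M_g,\Q)$. Every relation in the Chow ring is a relation in this sense. We assume $g\geq 3$ throughout.

\begin{mainthm}\label{thma}
Fix $A\geq 1$ and $\varepsilon>0$. For all sufficiently large $g$, the classes $\kappa_1,\ldots,\kappa_A$ satisfy no relation of degree at most $(1-\varepsilon)g$ on $\M_g$. More precisely, there is a $\delta>0$ such that for large $g$, every relation of degree at most $(1-\varepsilon)g$ contains a monomial in which the factors $\kappa_a$ with $a>A$ have total degree at least $\delta g$.
\end{mainthm}

The range is optimal up to $\varepsilon$, since all monomials of degree $g-1$ vanish. The next result allows infinitely many classes and holds in every genus. Recall from \cite{mumford} that on $\M_g$ the Chern character $\ch_a$ of the Hodge bundle is a nonzero multiple of $\kappa_a$ for $a$ odd, and is zero for $a>0$ even.

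\begin{mainthm}\label{thmb}
The classes $\kappa_5,\kappa_7,\kappa_9,\ldots$ satisfy no relation of degree at most $(2g-3)/3$ on $\M_g$. For every $N\geq 1$, the classes $\kappa_{2N},\kappa_{3N},\kappa_{4N},\ldots$ satisfy no relation of degree at most $\frac{N}{N+1}(g-2)$.
\end{mainthm}

For example, every relation of degree at most $(g-2)/2$ involves $\kappa_1$. The two theorems show that the Faber--Zagier conjecture holds on these subrings in the stated degrees, there being no relations at all.

If $\ch_1$ and $\ch_3$ are included we obtain an asymptotic statement. Let $h(g,d)$ be the dimension of the subspace of $H^{2d}(\M_g,\Q)$ spanned by monomials in the $\lambda$-classes. This is the image of the tautological ring of $\mathcal A_g$ under the Torelli map. Its dimension is at most $q(d)$, the number of partitions of $d$ into odd parts.

\begin{mainthm}\label{thmc}
As $g\to\infty$ we have $h(g,d)/q(d)\to 1$, uniformly for $d\leq \frac23 g-\frac12\sqrt g\log g$.
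\end{mainthm}

These results fall short of the Faber--Zagier conjecture, and our method cannot prove it. We detect classes only by Faber's pairing
\[ (r,r')\longmapsto \int_{\MM_g} r\,r'\,\lambda_g\lambda_{g-1}, \]
which has a kernel in genus $25$. What we show is that its kernel misses the subrings above. We also do not prove that $h(g,d)=q(d)$ in the range of Theorem \ref{thmc}.

The main tools are Faber's intersection number formula and an argument of functional transcendence. There are three steps. In Section \ref{first} we deduce the three theorems from one inequality, satisfied by the longest monomials of any relation. In Section \ref{second} we express the pairing through an explicit algebra of power series, and construct determinants in this algebra which isolate the factors of large index. This proves Theorems \ref{thmb} and \ref{thmc}, and reduces Theorem \ref{thma} to an approximation statement in $A$ variables. In Section \ref{third} we prove that statement. If it failed, certain ratios of entire functions would be rational along an algebraic curve, and we show that no such curve exists.

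Several ideas are borrowed. Triangularity of pairing matrices with respect to the length of a partition is a standard device; see in particular Pandharipande's work on the $\kappa$-ring of curves of compact type \cite{kappa}. The change of variables in Section \ref{second} is that of Kaufmann, Manin and Zagier \cite{kmz}. The dimension count in Section \ref{third} is modelled on Siegel's construction of auxiliary functions \cite{siegel}, and the last lemma uses the classical maximum term method for entire functions.

\section{The longest monomials of a relation}\label{first}

In this section we state the main inequality and derive its consequences. The inequality is proved in Sections \ref{second} and \ref{third}.

Let $P=\Q[\kappa_1,\kappa_2,\ldots]$, with graded pieces $P_d$. For $r\in P_{g-2}$ put
\[ \epsilon(r)=\int_{\MM_g} r\,\lambda_g\lambda_{g-1}, \]
and extend $\epsilon$ by zero to the other degrees. We call a nonzero $r\in P_d$ a \emph{numerical relation} if $\epsilon(rr')=0$ for all $r'\in P$. Every relation is a numerical relation. Indeed, a class on $\MM_g$ which vanishes on $\M_g$ is a sum of Gysin images from the normalized boundary divisors \cite[8.2.8]{deligne}, and $\lambda_g\lambda_{g-1}$ vanishes on each of these \cite{faber}.

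Given $A\geq 0$, the \emph{$A$-length} of a monomial is the number of its factors, with multiplicity, whose index is greater than $A$.

\begin{thm}\label{main}
Let $A\geq 0$ and $\eta>0$. There are nonnegative constants $c=c(A)$ and $C=C(A,\eta)$ with the following property. Let $A<a_1<a_2<\cdots$ be a finite or infinite sequence of integers. Let $r$ be a numerical relation of degree $d$ in genus $g$, involving only $\kappa_1,\ldots,\kappa_A$ and the $\kappa_{a_i}$. If
\[ \kappa_1^{\alpha_1}\cdots\kappa_A^{\alpha_A}\,\kappa_{a_{i_1}}\cdots\kappa_{a_{i_\ell}} \]
is a monomial of maximal $A$-length in $r$, then
\begin{equation}\label{ineq}\tag{$\ast$}
(1+\eta)d+C+\sum_{j=1}^\ell (i_j+c)>g-2 .
\end{equation}
When $A=0$ this holds with $c=1$ and $\eta=C=0$.
\end{thm}

The point is that a factor $\kappa_{a_i}$ contributes its position $i$ in the sequence to the sum in \eqref{ineq}, rather than its degree.

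\begin{proof}[Proof of Theorem \ref{thma}]
Take $a_i=A+i$ and $\eta=\varepsilon/2$. Choose a monomial of maximal $A$-length in a relation of degree $d\leq(1-\varepsilon)g$, and let $D$ be the total degree of its factors of index greater than $A$. The sum in \eqref{ineq} is at most $(1+c)D$, and $(1+\eta)d\leq(1-\varepsilon/2)g$. Hence $(1+c)D>\varepsilon g/2-C-2$, and we may take $\delta=\varepsilon/(4+4c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmb}]
Take $A=0$. For $a_i=2i+3$ we have $i+1=(a_i-1)/2$, so \eqref{ineq} reads $3d-\ell>2g-4$. This forces $d>0$, hence $\ell\geq 1$ and $3d>2g-3$. For $a_i=N(i+1)$ it reads $d+d/N>g-2$.
\end{proof}

For the next proof we use the Hardy--Ramanujan estimates \cite{hr}
\[ p(n)\asymp (n+1)^{-1}e^{\pi\sqrt{2n/3}},\qquad q(n)\asymp (n+1)^{-3/4}e^{\pi\sqrt{n/3}}, \]
where $p(n)$ is the number of all partitions of $n$.

\begin{proof}[Proof of Theorem \ref{thmc}]
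Take $A=0$ and $a_i=2i-1$. Then \eqref{ineq} reads $3d+3\ell>2g-4$. So the monomials of degree $d$ in the odd kappa classes with at most
\[ L=\tfrac{2g-4}{3}-d\geq \tfrac12\sqrt g\log g-2 \]
factors are linearly independent. If $d\leq L$ these are all of the monomials. Assume therefore that $d>L$, so that $d\to\infty$.

Sylvester's bijection takes a partition into $\ell$ odd parts, with largest part $2k+1$, to a partition into distinct parts with largest part $\ell+k$; see \cite{bessenrodt}. Removing that part, we find that at most $\sum_{k>L}q(d-k)$ monomials have more than $L$ factors. The terms with $k>d/2$ add up to $o(q(d))$. For $k\leq d/2$ we have $q(d-k)/q(d)=O(e^{-\pi k/(2\sqrt{3d})})$. As $3d\leq 2g$, these terms add up to
\[ q(d)\cdot O\big(\sqrt g\, e^{-\pi L/(2\sqrt{2g})}\big)=q(d)\cdot O\big(g^{1/2-\pi/(4\sqrt2)}\big). \]
The exponent of $g$ is negative.
\end{proof}

\begin{rem}
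Theorem \ref{thmc} is close to the limit of the method. The pairing has rank at most $p(g-2-d)$ in degree $d$, and the ratio $p(g-2-d)/q(d)$ is nonincreasing in $d$. At $d=\lceil\frac23g-\frac1{14}\sqrt g\log g\rceil$ this ratio is $g^{-1/4+3\pi/(28\sqrt2)+o(1)}$, which tends to zero. From this degree on, the numerical relations among $\lambda$-classes have dimension $(1-o(1))q(d)$.
\end{rem}

Finite and infinite families can also be combined.

\begin{cor}
Let $S$ be a set of positive integers of upper density $\rho$, and fix $A\geq 0$ and $\varepsilon>0$. There is a $B$ such that for large $g$, the classes $\kappa_1,\ldots,\kappa_A$ together with all $\kappa_a$ for $a\in S$, $a\geq B$, satisfy no relation of degree at most $(\frac1{1+\rho}-\varepsilon)g$.
\end{cor}

\begin{proof}
Let $\eta>0$, and let $a_1<a_2<\cdots$ be the elements of $S$ which are at least $B$. If $B$ is large then $i+c\leq(\rho+\eta)a_i$ for all $i$. Thus \eqref{ineq} gives $(1+\rho+2\eta)d+C>g-2$. Choose $\eta$ small.
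\end{proof}

\section{The pairing and an algebra of power series}\label{second}

We now reduce Theorem \ref{main} to a statement about power series in $A$ variables. From here on we use complex coefficients.

\subsection{Faber's formula}

Let $\Lambda=\C[[s_1,s_2,\ldots]]$ be the completion of the polynomial ring for the grading $\deg s_a=a$. We write $[f]_d$ for the part of degree $d$ of $f\in\Lambda$, and $\Lambda_{>d}$ for the ideal of series with no terms of degree at most $d$. Put
\[ E(s)=\exp\Big(-\sum_{a\geq1}s_a\kappa_a\Big). \]
If $\theta\in P_{g-2-d}\otimes\C$, then $\epsilon(\theta E(s))$ is a polynomial of degree $d$ in the $s_a$. The coefficient of $\prod s_a^{n_a}$ in it is $\epsilon(\theta\prod\kappa_a^{n_a})$, multiplied by the nonzero number $\prod(-1)^{n_a}/n_a!$. We need to know which polynomials arise in this way.

Define $t_k$ and $W_m$ in $\Lambda$, for $k,m\geq 0$, by
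\[ \sum_{k\geq0}t_kz^k=\exp\Big(\sum_{a\geq1}s_az^a\Big),\qquad W_m=\sum_{k\geq0}\frac{t_k}{(2k+2m+1)!!}. \]

The only geometric input is the following formula. Let $\pi\colon\MM_{g,n}\to\MM_g$ be the forgetful map, and let $k_1,\ldots,k_n\geq1$ have sum $g-2$. Then
\[ \int_{\MM_g}\pi_\ast\big(\psi_1^{k_1+1}\cdots\psi_n^{k_n+1}\big)\lambda_g\lambda_{g-1}
=c_g\,\frac{(2g-2)(2g-1)\cdots(2g-3+n)}{\prod_i(2k_i+1)!!}, \]
where $c_g\neq0$ depends only on $g$. It was conjectured in \cite{faber} and proved in \cite{gp,givental}; see \cite{liuxu,bs} for other proofs. The constant is nonzero by \cite{fabernonvanishing}.

\begin{lem}\label{faberlem}
We have $\epsilon(E(s))=c_g\,[W_0^{2-2g}]_{g-2}$.
\end{lem}

\begin{proof}
The pushforward above is a sum over the permutations of $\{1,\ldots,n\}$. Each permutation contributes the product, over its cycles $\gamma$, of the kappa class with index $\sum_{i\in\gamma}k_i$ \cite{ac}. Since $\sum_{j\geq1}\frac1j(-\sum_{k\geq1}t_kz^k)^j=-\sum s_az^a$, the exponential formula gives
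\[ E(s)=\sum_{n\geq0}\frac{(-1)^n}{n!}\sum_{k_1,\ldots,k_n\geq1}t_{k_1}\cdots t_{k_n}\,\pi_\ast\big(\psi_1^{k_1+1}\cdots\psi_n^{k_n+1}\big). \]
Applying $\epsilon$ gives $c_g$ times the part of degree $g-2$ of the binomial series for $(1+(W_0-1))^{2-2g}$.
\end{proof}

Each $W_m$ is a unit of $\Lambda$. Put
\[ u=\frac{3W_1}{W_0},\qquad w_m=\frac{W_m}{W_0\,u^m}. \]
The constant term of $u$ is $1$, and that of $w_m$ is $1/(2m+1)!!$. Note that $w_0=1$ and $w_1=1/3$. For a real number $M\geq 0$, let $Z_M\subset\Lambda$ be the span of the monomials $w_{m_1}\cdots w_{m_n}$ with $m_1+\cdots+m_n\leq M$. Then $Z_MZ_{M'}\subseteq Z_{M+M'}$. These spaces do not depend on $g$.

\begin{prop}\label{tests}
Let $M=g-2-d\geq0$. For every $f\in Z_M$ there is a $\theta\in P_M\otimes\C$ such that
\[ \epsilon(\theta E(s))=\big[W_0^{2-2g}u^Mf\big]_d. \]
\end{prop}

\begin{proof}
Take a second set of variables $s'_a$, with corresponding polynomials $t'_m$. We have $E(s+s')=E(s)E(s')$ and $W_0(s+s')=W_0+\sum_{m\geq1}t'_mW_m$. The $t'_m$ with $m\geq 1$ freely generate $\C[s'_1,s'_2,\ldots]$. Apply Lemma \ref{faberlem} to $s+s'$, and take the coefficient of $t'_{m_1}\cdots t'_{m_n}$ for a partition $m_1+\cdots+m_n=M$. As the binomial coefficients $\binom{2-2g}{n}$ are nonzero, we find that
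\[ \Big[W_0^{2-2g}\prod_{j}\frac{W_{m_j}}{W_0}\Big]_d \]
has the form $\epsilon(\theta E(s))$. If $f$ is one of the monomials spanning $Z_M$, then $u^Mf$ is a constant multiple of such a product $\prod W_{m_j}/W_0$, obtained by adding parts equal to $1$.
\end{proof}

\subsection{Determinants}

The identity $kt_k=\sum_aa\,s_at_{k-a}$ implies that
\begin{equation}\label{rec}
W_{m-1}=(2m+1)W_m+2\sum_{a\geq1}a\,s_aW_{m+a}\qquad(m\geq1).
\end{equation}
Dividing by $W_0u^m$ we get
\begin{equation}\label{rec2}
(2m+1)w_m=u^{-1}w_{m-1}-2\sum_{a\geq1}a\,s_au^aw_{m+a}.
\end{equation}

\begin{lem}\label{vandermonde}
If $j_1,\ldots,j_n\geq-1$ are distinct integers, then the matrix $(w_{m+j_k})_{1\leq m,k\leq n}$ is invertible over $\Lambda$.
\end{lem}

\begin{proof}
It suffices to consider constant terms. Multiply the $k$th column by $(2n+2j_k+1)!!$. The $m$th row then consists of the values at $j_1,\ldots,j_n$ of a polynomial of degree exactly $n-m$. So the determinant is a nonzero multiple of a Vandermonde determinant.
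\end{proof}

Fix $A\geq0$. Let $\OO=\C[[s_1,\ldots,s_A]]$, and let $J^\ell\subset\Lambda$ be the ideal of series all of whose monomials have $A$-length at least $\ell$. Thus $\Lambda=\OO\oplus J$, where $J=J^1$, and we identify $\Lambda/J$ with $\OO$. An element of $J/J^2$ is a sum $\sum_{k>A}h_ks_k$ with $h_k\in\OO$.

For $b\geq A+2$, let $R_b$ be the determinant of the square matrix with rows
\[ \big(w_{m-1},\,w_{m+1},\ldots,w_{m+A},\,(2m+1)w_m\big),\qquad m\in\{1,\ldots,A+1,b\}. \]
The entries of row $m$ lie in $Z_{m+A}$. So there is a constant $c$, depending only on $A$, such that
\[ R_b\in Z_{i+c}\quad\text{for } b\leq A+1+i. \]

\begin{ex}\label{exzero}
For $A=0$ we have $R_b=(2b+1)w_b-w_{b-1}\in Z_b$. In this case we take $c=1$.
\end{ex}

\begin{lem}\label{linear}
Each $R_b$ lies in $J$. Given $A<a_1<\cdots<a_i$, there is an $\OO$-linear combination $L_i$ of $R_{A+2},\ldots,R_{A+1+i}$ in whose class modulo $J^2$ the coefficient of $s_{a_i}$ is $1$, and the coefficients of $s_{a_1},\ldots,s_{a_{i-1}}$ are $0$.
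\end{lem}

\begin{proof}
Substitute \eqref{rec2} in the last column. The term $u^{-1}w_{m-1}$ and the terms with $a\leq A$ are multiples of the other columns. Hence
\[ R_b=-2\sum_{k>A}k\,s_ku^kD_b(k), \]
where $D_b(k)$ is the same determinant with last column $w_{m+k}$. In particular $R_b\in J$.

Consider the matrix of Lemma \ref{vandermonde} of size $A+1+i$, with columns indexed by $-1,1,\ldots,A,a_1,\ldots,a_i$. Both this matrix and its upper left block of size $A+1$ are invertible. The $i\times i$ matrix $(D_b(a_k))$, where $A+2\leq b\leq A+1+i$ and $1\leq k\leq i$, is the Schur complement of that block multiplied by the determinant of the block. So it is invertible over $\Lambda$, and hence modulo $J$. We may therefore prescribe the $i$ coefficients arbitrarily.
\end{proof}

The $L_i$ account for the factors of index greater than $A$. For the remaining factors we need the following result, proved in the next section.

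\begin{prop}\label{approx}
For every $A\geq 0$ and $\eta>0$ there is a $C\geq 0$ such that the map $Z_{\eta d+C}\to\OO/\OO_{>d}$ is surjective for all $d\geq0$.
\end{prop}

For $A=0$ we have $\OO=\C$, and the conclusion is trivially true with $\eta=C=0$.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that \eqref{ineq} fails. Put $s^\alpha=s_1^{\alpha_1}\cdots s_A^{\alpha_A}$, and
\[ \mu=s^\alpha s_{a_{i_1}}\cdots s_{a_{i_\ell}},\qquad F=s^\alpha L_{i_1}\cdots L_{i_\ell}\in J^\ell. \]
Expand $F$ as a finite sum of terms $h\,R_{b_1}\cdots R_{b_\ell}$, with $h\in\OO$ and $b_j\leq A+1+i_j$. By Proposition \ref{approx}, each $h$ is congruent modulo $J+\Lambda_{>d}$ to an element of $Z_{\eta d+C}$. Replacing each $h$ by such an element gives a series $f$. Since \eqref{ineq} fails, we have $f\in Z_M$ with $M=g-2-d$. Since each $R_b$ lies in $J$, we have
\[ f\equiv F\pmod{J^{\ell+1}+\Lambda_{>d}}. \]

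Now set to zero all variables other than $s_1,\ldots,s_A$ and the $s_{a_i}$. Modulo $J^2$, the series $L_i$ becomes $s_{a_i}$ plus terms of degree greater than $a_i$. As $\mu$ has degree $d$, it follows that $f\equiv\mu$ modulo $J^{\ell+1}+\Lambda_{>d}$. The same congruence holds for $W_0^{2-2g}u^Mf$, because $W_0$ and $u$ have constant term $1$.

Let $\theta$ be given by Proposition \ref{tests}. Among the monomials in the remaining variables of $A$-length at most $\ell$, the only one occurring in $\epsilon(\theta E(s))$ is $\mu$. Thus $\theta$ pairs nontrivially with exactly one monomial of $r$. So $\epsilon(\theta r)\neq0$, a contradiction.
\end{proof}

\section{The case of finitely many variables}\label{third}

It remains to prove Proposition \ref{approx} for $A\geq1$. In this section we put $s_a=0$ for $a>A$, and keep the notation $W_m$, $w_m$, $u$ and $Z_M$ for the images in $\OO$. The maximal ideal of $\OO$ is denoted by $\m$.

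\subsection{A transcendence lemma}

For $s\in\C^A$ and $x>0$, Cauchy's inequality gives $|t_k(s)|\leq x^k\exp(\sum|s_a|x^{-a})$. Since $(2k+2m+1)!!\geq k!\,m!$, each $W_m$ is an entire function on $\C^A$, and
\begin{equation}\label{upper}
|W_m(s)|\leq\frac1{m!}\exp\Big(x+\sum_{a=1}^A|s_a|x^{-a}\Big).
\end{equation}
From $\partial t_k/\partial s_a=t_{k-a}$ we get $\partial W_0/\partial s_a=W_a$.

\begin{lem}\label{curve}
Let $Y$ be a smooth connected affine curve, and $Y\to\C^A$ a finite morphism whose image contains the origin. Then the meromorphic functions $f_m=W_m/W_0$ on $Y$ are not all rational.
\end{lem}

\begin{proof}
Suppose that they are. None of them is identically zero, as one sees over the origin. The differential $\ud W_0/W_0=\sum_{a\leq A}f_a\,\ud s_a$ is rational, so $W_0$ has finitely many zeros on $Y$. Hence the number of poles of $f_m$ on $Y$, with multiplicity, is bounded independently of $m$. We shall show that at each puncture of $Y$ the order of vanishing of $f_m$ tends to infinity with $m$. Then $f_m$ has more zeros than poles for large $m$, which is absurd.

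Fix a puncture, with local coordinate $\tau$. All estimates below are for $\tau\to0$, with constants independent of $m$. Some $s_a$ has a pole at the puncture, since the morphism is finite. Let
\[ \sigma=\max_a\frac{-\ord_\tau s_a}{a+1}>0, \]
let $k$ be the largest index attaining the maximum, and put $x=|\tau|^{-\sigma}$. Then $s_a=O(x^{a+1})$ for all $a$, and $|s_k|\asymp x^{k+1}$. There is a $\gamma>0$ such that $s_a=O(x^{a+1-\gamma})$ for $a>k$. By \eqref{upper} there is a constant $C_1$ with
\[ |W_m|\leq e^{C_1x}/m!. \]
Since $\ud W_0/W_0$ is meromorphic at the puncture, $W_0$ is the product of a power of $\tau$, a holomorphic unit, and $e^{Q(1/\tau)}$ for a polynomial $Q$. The upper bound holds in all directions, so $Q$ has degree at most $\sigma$. Therefore $|W_0|\geq e^{-C_2x}$ for a constant $C_2$.

Choose $0<\beta<1$ with $A\beta<\gamma$, and put $y=x^{1-\beta}$. For each small $\tau$ let
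\[ T=\max_{m\geq0}|W_m|y^m, \]
and let $n=n(\tau)$ be an index where the maximum is attained. We have $e^{-C_2x}\leq T\leq e^{C_1x}x^n/n!$. Since $x^n/n!\leq e^{-n}$ for $n\geq e^2x$, this implies $n=O(x)$.

We claim that $n\leq k$ when $\tau$ is small. Otherwise, apply \eqref{rec} with $m=n-k\geq1$, solve for the term $a=k$, and multiply by $y^m/T$. This gives
\[ 2k|s_k|y^{-k}\leq y+(2m+1)+2\sum_{a\neq k}a|s_a|y^{-a}. \]
The left side is $\asymp x^{1+k\beta}$. On the right, the terms with $a<k$ are $O(x^{1+(k-1)\beta})$, and all other terms are $O(x)$. This is impossible for large $x$, which proves the claim.

It follows that for all small $\tau$ and all $m$,
\[ |f_m|\leq y^{-m}\max_{0\leq j\leq k}|f_j|y^j. \]
The maximum is bounded by a fixed power of $|\tau|^{-1}$. Thus $\ord_\tau f_m\geq\sigma(1-\beta)m-O(1)$, as required.
\end{proof}

\begin{prop}\label{trdeg}
Let $\p\subset\OO$ be a prime ideal with $n=\dim\OO/\p\geq1$. The subfield $K=\C(w_2,w_3,\ldots)$ of the fraction field of $\OO/\p$ has transcendence degree greater than $n$.
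\end{prop}

\begin{proof}
The equations \eqref{rec2} for $1\leq m\leq A+1$ form a linear system over $K$ in the unknowns $u^{-1},s_1u,\ldots,s_Au^A$. Its determinant is a unit of $\OO$ by Lemma \ref{vandermonde}. Hence $K$ contains $u$, all $s_a$, and all $W_m/W_0=u^mw_m$.

Suppose that $K$ has transcendence degree at most $n$. Let $X\subseteq\C^A$ be the irreducible variety defined by $\mathfrak q=\p\cap\C[s_1,\ldots,s_A]$. It contains the origin. Its function field lies in $K$, and its completed local ring at the origin surjects onto $\OO/\p$. So $\dim X=n$, and $K$ is algebraic over $\C(X)$. For each $m$ there is therefore a binary form $G_m$, with coefficients in $\C[s_1,\ldots,s_A]$ not all in $\mathfrak q$, such that $H_m=G_m(W_m,W_0)$ lies in $\p$.

The entire function $H_m$ vanishes identically on $X$. Indeed, $X$ is irreducible as an analytic space. So otherwise the zero locus of $H_m$ on $X$ would have dimension less than $n$, and so would the ring $\OO/(\mathfrak q,H_m)$. But this ring surjects onto $\OO/\p$.

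As $\C$ is uncountable, there is a point of $X\setminus\{0\}$ at which every $G_m$ has a nonzero coefficient. Join it to the origin by a closed irreducible curve in $X$, and let $Y$ be the normalization of this curve. Each $W_m/W_0$ is meromorphic on $Y$ and algebraic over $\C(Y)$. It thus has polynomial growth at the punctures, and is rational. This contradicts Lemma \ref{curve}.
\end{proof}

\subsection{The dimension count}

\begin{proof}[Proof of Proposition \ref{approx}]
Fix $\eta>0$. Call an ideal $I\subseteq\OO$ \emph{good} if there is a $C\geq0$ such that
\begin{equation}\label{good}
\OO=Z_{\eta d+C}+I+\OO_{>d}\qquad\text{for all } d\geq0.
\end{equation}
We must show that the zero ideal is good.

Ideals of finite colength are good. To see this, apply Lemma \ref{linear} with $A$ replaced by $0$ and $a_i=i$. It gives polynomials $L_i$ in the $w_m$ with no constant term, whose linear terms are $s_i$ plus a combination of $s_{i+1},s_{i+2},\ldots$. The images of $L_1,\ldots,L_A$ span $\m/\m^2$. So $\bigcup_MZ_M$ surjects onto every quotient of $\OO$ of finite length.

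Suppose that some ideal is not good. Since $\OO$ is Noetherian, we may choose $I$ maximal among such ideals. Then $n=\dim\OO/I\geq1$. For an integer $M\geq1$ put $k=\lceil M/\eta\rceil$. We claim that
\begin{equation}\label{claim}
Z_M\cap(I+\OO_{\geq k})\subseteq I.
\end{equation}

Suppose that $f$ lies in the left side but not in $I$. Then $I+(f)$ is good, with some constant $C$. We prove \eqref{good} for $I$, with the same constant, by induction on $d$. Given $h\in\OO$, write
\[ h\equiv f_0+fh_1\pmod{I+\OO_{>d}} \]
with $f_0\in Z_{\eta d+C}$ and $h_1\in\OO$. If $d<k$, then $fh_1\in I+\OO_{>d}$ and we are done. If $d\geq k$, then by induction $h_1$ is congruent modulo $I+\OO_{>d-k}$ to some $f_1\in Z_{\eta(d-k)+C}$. It follows that $h\equiv f_0+ff_1$ modulo $I+\OO_{>d}$, and $ff_1\in Z_{\eta d+C}$ because $M\leq\eta k$. So $I$ is good, contrary to its choice. This proves \eqref{claim}.

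By \eqref{claim}, the image of $Z_M$ in $\OO/I$ injects into $\OO/(I+\OO_{\geq k})$. Since $\m^k\subseteq\OO_{\geq k}$, its dimension is at most
\[ \dim_\C\OO/(I+\m^k)=O(M^n). \]
Now choose a prime $\p\supseteq I$ with $\dim\OO/\p=n$. By Proposition \ref{trdeg}, some $n+1$ of the $w_m$ are algebraically independent modulo $\p$. Counting monomials in them, we see that the image of $Z_M$ in $\OO/\p$ has dimension at least a positive constant times $M^{n+1}$. This is a contradiction for large $M$.
\end{proof}

This completes the proof of Theorem \ref{main}, and with it those of Theorems \ref{thma}, \ref{thmb} and \ref{thmc}.

\begin{rem}
The Noetherian induction gives no bound for $C$. So the genus from which Theorem \ref{thma} applies is not made explicit. Theorems \ref{thmb} and \ref{thmc} use only the case $A=0$, and do not depend on this section.
\end{rem}

\end{document}
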